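# Limits of newforms of level 8 and the degrees of their Hecke fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, as the weight tends to infinity through a set of density one, the Hecke field of *every* newform of level 8 has degree tending to infinity. In particular, in almost all weights there is no newform of level 8 with rational coefficients. The underlying result concerns 2-adic limits: the weights of the newforms defined over a given 2-adic field accumulate only on a set of measure zero. The proof converts the eigenvalue problem for $T_5$ into a second order differential equation and performs a descent along the binary digits of the weight.

## 1. Introduction

Let $f=\sum a_n(f)q^n$ be a newform of even weight $k$ on $\Gamma_0(N)$, and let $\mathbb Q_f$ be the number field generated by its coefficients. The $p$-adic Galois representations attached to $f$ have coefficients in the completions of $\mathbb Q_f$.

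One often studies such representations by letting the weight tend to infinity while it converges $p$-adically. Chitrao, Ghate and Yasuda [CGY] obtain semi-stable representations in this way, as limits of crystalline ones defined over a fixed $p$-adic field. Hida and Coleman families supply global sequences of the same kind, whose weights accumulate on an open subset of $\mathbb Z_p$. Buzzard [Buz] has asked whether the $p$-adic coefficient fields at a fixed level have bounded degree (see also [KRW]).

This paper studies a level at which the opposite happens. We take $N=8$ and $p=2$, so that $f$ is supercuspidal at $p$.

### 1.1. Notation

- $\mathcal O$ is the ring of integers of $\mathbb C_2$, with maximal ideal $\mathfrak m$; a bar denotes reduction modulo $\mathfrak m$
- $\pi$ is a cube root of $2$, with a fixed compatible system of roots $\pi^{1/2^i}$, and $\Lambda=\mathbb Z_2[\pi]$
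- $E\subset\mathbb C_2$ is a finite extension of $\mathbb Q_2(\pi)$, and $W$ is the ring of Witt vectors of its residue field
- $R\langle\ \rangle$ denotes a Tate algebra
- $z=2x$, $\ \theta=z\,d/dz=x\,d/dx$ and $D=2\theta$.

### 1.2. Limits of newforms

Let $\mathrm{Wt}(E)$ be the set of $k$ for which there are a newform $f$ of weight $k$ on $\Gamma_0(8)$ and an embedding $\mathbb Q(a_5(f))\to E$.

**Theorem 1.1.** *For every $E$, the closure of $\mathrm{Wt}(E)$ in $\mathbb Z_2$ has Haar measure zero.*

Thus, for almost every $\kappa\in\mathbb Z_2$, the 2-adic coefficient fields have degree tending to infinity along every sequence of newforms of level 8 whose weights converge to $\kappa$.

### 1.3. Relation with Maeda's conjecture

Maeda's conjecture [HM] predicts that the newforms of level 1 and weight $k$ form one Galois orbit. Its generalization by Tsaknias [Tsa] (see also [DPT]) predicts two orbits at level 8 for large $k$, each of size about $k/8$. Roberts [Rob] conjectures that there is no non-CM newform with rational coefficients in weight $k\ge52$. At level 8, his tables contain rational newforms in the weights $4\le k\le16$ and none for $18\le k\le50$.

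**Theorem 1.2.** *Let $d(k)$ be the minimum of $[\mathbb Q_f:\mathbb Q]$ over the newforms $f$ of weight $k$ on $\Gamma_0(8)$. Then $d(k)\to\infty$ along a set of density one in the even integers. In particular, the weights of the rational newforms of level 8 have density zero.*

**Remarks.**

1. The lower bounds for Hecke fields in [Ser], [BPR] and [Hid] require the level or the conductor of the character to grow. At a fixed level, the evidence for the conjectures above is mainly computational [GM], [Tsa]. We know of no earlier level for which the conclusion of Theorem 1.2 has been established.
2. We do not prove irreducibility, a rate of growth for $d(k)$, or finiteness of the set of exceptional weights.

### 1.4. Computing along the digits of the weight

In Section 4 we show that each eigenvalue of $T_5$ gives an equation $4\theta^2y=Q(z)y$ with no logarithmic solution. Its exponents differ by about $k/4$. In Section 3 we construct transformations which preserve the field of definition of such an equation and divide the exponent difference by about 2 or 4.

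We follow the coefficient $t$ of $z^2$ in $Q$ through these transformations. One of them extracts a square root of $t$, which tends to force wild ramification. Another inverts the map $s\mapsto s+s^{-2}$ modulo $\mathfrak m$, which enlarges the residue field. In Section 5 we find the few patterns of transformations that can continue forever inside $E$. In Section 6 we show that the equations following these patterns almost never come from $T_5$.

The transformations are explicit versions of Frobenius descent [CD] and of the Darboux transformation. The question of which accessory parameters survive infinitely many descents goes back to Dwork (see [Beu]). Our model for $T_5$ is the operator of Lubotzky, Phillips and Sarnak [LPS]. The averaging argument in Proposition 6.2 is in the spirit of Yomdin [Yom].

## 2. Second order equations

Let $R$ be a Noetherian flat $\mathbb Z_2$-algebra, complete for an ideal $I$ containing $2$. Unless otherwise stated, $I=2R$. A *potential* with *exponent* $h$ is a series
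$$Q=h^2+c_1z+c_2z^2+\cdots,$$
and it stands for the equation $4\theta^2y=Qy$. We always write $\sigma=c_1/4$ and $t=c_2$. The *tail* of $Q$ is $Q_{\ge3}=\sum_{i\ge3}c_iz^i$. We call $Q$ *cubic* if its tail is $z^3$.

A potential over $\mathbb C_2$ is *log-free* if $h\in\mathbb Z$ and the equation has two independent solutions in $z^{h/2}\mathbb C_2((z))$.

Removing the first order term from $(\theta-\beta)(\theta-\beta')y=Cy$ gives the potential
$$(\beta'-\beta)^2+2\theta(\beta'-\beta)+4C.\tag{1}$$
In particular, if $A=\sum_{i\ge1}A_iz^i$ and $B=\sum_{i\ge1}B_iz^i$, then the operator $D(D-2h)-AD-B$ has potential
$$(h+A/2)^2-\theta A+B.\tag{2}$$

A change of coordinate $\phi\in zR[[z]]^\times$ acts by
$$\phi^*Q=1+(Q\circ\phi-1)(\theta\phi/\phi)^2-2z^2\{\phi\},$$
where $\{\phi\}=\phi'''/\phi'-\frac32(\phi''/\phi')^2\in2R[[z]]$ is the Schwarzian derivative. This action preserves log-freeness. For $\phi=z(1+\xi)$, the term linear in $\xi$ is
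$$\mathcal L_\xi Q=\xi\,\theta Q+2Q\,\theta\xi-2\theta^3\xi .$$

**Lemma 2.1.** *Let $Q\in R[[z]]$ have $c_1\in I$ and $c_3\in R^\times$.*

1. *The map $\xi\mapsto(\mathcal L_\xi Q)_{\ge3}$ is a bijection $R[[z]]\to z^3R[[z]]$.*
2. *If $T\in z^3R[[z]]$ and $T\equiv Q_{\ge3}\bmod I$, there is a unique $\phi\equiv z\bmod I$ such that $\phi^*Q$ has tail $T$.*
3. *If $I=2R$, this $\phi$ does not change $c_1$ and $c_2$ modulo $4$.*

*Proof.* Modulo $I$, the map in (1) is multiplication by $\theta Q$, which is $z^3$ times a unit. This gives (1), and (2) follows by successive approximation. If $\phi=z(1+2\xi)$, then $\phi^*Q\equiv Q+2\xi\,\theta Q\bmod4$, which gives (3). ∎

**Lemma 2.2.** *Let $Q\in R[[z]]$ have $h\equiv1$, $c_1\equiv0$ and $c_3\equiv1\bmod I$. There is a unique $\phi$ with $\phi'(0)\equiv1\bmod I$ such that $\phi^*Q$ is cubic. If $I=2R$ and $\sigma\in R$, then $\phi$ does not change $\sigma$ modulo $2$ or $t$ modulo $4$.*

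*Proof.* Modulo $I$, the series $q=(Q-1)/z^2=t+z+\cdots$ is transformed into $(q\circ\phi)\phi'^2$. If $\phi=z+\xi z^j+\cdots$ with $j\ge2$, this is $q+\xi z^j+O(z^{j+1})$. Hence $\phi$ exists and is unique modulo $I$, and Lemma 2.1 lifts it uniquely.

For the last claim, note that $h^2-1$ and $c_1$ lie in $4R$. The new $c_1$ is $\phi'(0)c_1+(h^2-1)\phi''(0)/\phi'(0)$, and the new $t$ is $\phi'(0)^2t$ modulo $4$. ∎

If $\alpha^2=t$, then by (1) the potential $Q$ belongs to the equation
$$(\theta-h-\alpha z)\theta y=\Big(\rho z+\tfrac14Q_{\ge3}\Big)y,\qquad \rho=\sigma-\tfrac{h-1}2\alpha .\tag{3}$$
For $y=\sum y_jx^j$, this reads
$$\tfrac12j(j-h)\,y_j=(\rho+\alpha(j-1))\,y_{j-1}+\sum_{i\ge3}2^{i-3}c_i\,y_{j-i}.\tag{4}$$

**Lemma 2.3.** *Let $Q$ be log-free, with $c_i\in\mathcal O$ for $i\ge2$. Then $c_1\in2\mathcal O$. If $h$ is odd, then $\sigma\in\mathcal O$.*

*Proof.* We may assume $h>0$. There is a solution $x^{-h/2}\sum y_jx^j$ with $y_0=1$, and $j(j-h)y_j=\sum_{i\ge1}2^{i-2}c_iy_{j-i}$. The condition at $j=h$ is a monic equation of degree $h$ for $c_1/2$, with integral coefficients. If $h$ is odd, then $j(j-h)/2$ is an integer, and the same argument applies to (4) and $\rho$. ∎

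## 3. Three transformations

Primes denote the coefficients of the transformed potential. The constructions commute with specialization of the parameters.

### 3.1. Halving

Let $h=2n$. Define $\gamma$ and $\kappa$ by
$$c_1=2(1-h^2)\gamma,\qquad t=\pi^5\kappa-3(1-h^2)\gamma^2.\tag{5}$$

**Proposition 3.1.**

1. *If $Q\in\mathcal O_E[[z]]$ is log-free with even exponent, then $\gamma,\kappa\in\mathcal O_E$.*
2. *Let $Q\in R[[z]]$, where $R$ is a $\Lambda$-algebra containing $n,\gamma,\kappa$. Suppose that $c_3\equiv1$ and $c_4\equiv\epsilon+t^2\bmod2$, with $\epsilon\in\{0,1\}$. Then there is a cubic potential $Q'$ over $R$ with exponent $n$, log-free whenever $Q$ is, such that*
$$c_1'\equiv2\kappa\bmod4,\qquad t'\equiv\pi^2(\gamma+\epsilon)\bmod\pi^5 .$$

*Proof.* In both cases $\gamma$ is integral, using Lemma 2.3 for (1). The substitution $z\mapsto z/(1-\gamma z)$ gives a potential with
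$$\tilde c_1=0,\qquad \tilde c_2=\pi^5\kappa,\qquad \tilde c_3\equiv c_3,\qquad \tilde c_4\equiv c_4+c_3\gamma+\gamma^4\pmod2 .$$
Put $z=\pi v$. The odd part of the potential is now divisible by $2v^3$.

For odd $j$, the substitution $\phi=v(1+\xi v^j)$ with $\xi$ constant adds $2j(h^2-j^2)\xi$ to the coefficient of $v^j$ and fixes the earlier coefficients. Here $j(h^2-j^2)$ is a unit. The odd part remains divisible by $2$, since $\phi^2$ and $(\theta\phi/\phi)^2$ are even series modulo $2$. So we can remove the odd terms for $j=3,5,\dots$ in turn. We obtain an integral even potential $h^2+\sum b_iv^{2i}$ with $b_1=\pi^2\tilde c_2$ and $b_2=\pi^4\tilde c_4$.

Its equation is the pullback under $z'=v^2/\pi^2$ of the equation with potential
$$n^2+2\kappa z'+\pi^2\tilde c_4z'^2+\sum_{i\ge3}\pi^{2i-6}b_iz'^i.$$
This potential is log-free if $Q$ is. Now (1) follows from Lemma 2.3.

In case (2), we have $\tilde c_4\equiv\gamma+\epsilon\bmod2$, and the potential in $v$ is initially zero modulo $2$. The composite substitution satisfies $\theta\phi/\phi\equiv1+v^3+O(v^5)\bmod 2$. Hence the even potential is congruent to $1+(\theta\phi/\phi)^2\equiv v^6+O(v^{10})$. Thus $b_3\equiv1$ and $b_4\equiv0\bmod2$, and the tail above is $z'^3$ modulo $2$. Apply Lemma 2.1. ∎

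### 3.2. Quartering

We grade modulo $3$, giving $\sigma$ and $\alpha$ degree $1$, $t$ degree $2$, and the coordinate degree $-1$. Cubic potentials are then homogeneous of degree $0$.

**Proposition 3.2.** *Let $Q$ be cubic with exponent $h=4n+1$.*

1. *If $Q$ is log-free, $\sigma,t\in\mathcal O_E$, and $\sigma^3+t\sigma+1$ is a unit, then $\sigma\in2\mathcal O_E$.*
2. *There is a homogeneous potential $Q'$ over $\mathbb Z_2\langle n,\sigma/2,t\rangle$ with exponent $n+1$, log-free whenever $Q$ is, such that*
$$c_1'\equiv\sigma,\quad t'\equiv(1+2n)t\pmod4,\qquad c_3'\equiv1,\quad c_4'\equiv t^2\pmod2 .$$

*Proof.* The proof has three steps. We construct $Q'$ after adjoining $\alpha=\sqrt t$, compute it modulo $4$, and then remove $\alpha$.

*Step 1.* Write a solution of (3) as $y=\sum_{i=0}^3x^iY_i(Z)$, where $Z=x^4$. In this proof $\theta=Z\,d/dZ$ and $D=2\theta$. Put
$$\delta_i=\tfrac12(2D+i)(2D+i-h),\qquad r_i=\rho+\alpha(2D+i).$$
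These lie in the skew power series ring $\mathcal A=R[[Z,D]]$, where $DZ=Z(D+2)$. The recurrence (4) becomes
$$\begin{aligned}\delta_0Y_0&=Z(r_3Y_3+Y_1),&\qquad\delta_1Y_1&=r_0Y_0+ZY_2,\\ \delta_2Y_2&=r_1Y_1+ZY_3,&\delta_3Y_3&=r_2Y_2+Y_0.\end{aligned}\tag{6}$$

Divide the first equation by $Z$. Together with the last two, it gives a system for $Y_1,Y_2,Y_3$ whose determinant modulo $(2,Z,D)$ is the unit $\sigma^3+t\sigma+1$. So each $Y_i$ is obtained from $Y_0$ by an operator in $\mathcal A+\mathcal AZ^{-1}D$. Substituting into the remaining equation and multiplying by $Z$, we get $PY_0=0$ with $P\in\mathcal A$. Modulo $Z$, the operator $P$ is a unit times $D(D-2n-2)$. By Weierstrass preparation, $P$ is a unit times
$$D(D-2n-2)-AD-B,\qquad A,B\in ZR[[Z]].$$

The ring $\mathcal A/2$ is commutative, and there $P$ is a unit times the determinant of (6), which is
$$D^2+D^4+\sigma(\sigma^3+t\sigma+1)Z+tZ^2+Z^3.$$
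This involves only even powers of $D$. Hence
$$A\equiv0,\qquad B+B^2\equiv\sigma(\sigma^3+t\sigma+1)Z+tZ^2+Z^3\pmod2.\tag{7}$$
So the potential $Q'_\alpha$ given by (2) is integral. It is log-free if $Q$ is, because $Y_0$ determines $y$. Its linear coefficient is $\sigma(\sigma^3+t\sigma+1)$ modulo $2$, so Lemma 2.3 proves (1).

*Step 2.* Now let $R=\mathbb Z_2\langle n,\sigma/2,\alpha\rangle$. Put $m=2n$, $d=1+D$ and $e=1+2D$. Modulo $4$, the element $e$ is central, $e^2\equiv1$, and
$$\delta_0\equiv-eD,\quad \delta_1\equiv e(D-m),\quad \delta_2\equiv ed,\quad \delta_3\equiv-e(d-m),\quad r_3\equiv-r_1,\quad r_1^2\equiv t .$$
Also $r_2\equiv0\bmod2$. If we omit the term $r_2Y_2$, the elimination gives
$$P_0=(Z\delta_1-Z^2\delta_2^{-1}r_1)(Z^{-1}\delta_0-r_3\delta_3^{-1})-Zr_0-Z^2\delta_2^{-1}Z\delta_3^{-1}.$$
The omitted term contributes $r_2d^{-4}(\alpha Dd+tZ+Z^2)^2$ modulo $4$. This is $r_2td^{-2}P_0$ modulo $(4,Z^3)$, so it only changes $P_0$ by a unit at this precision.

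The coefficient of $Z$ in $P_0$ is
$$\frac{r_1D}{d-2}+\frac{r_3(D-m)}{d-m}-r_0\equiv\frac{\alpha(2D+m)}{d^2}+\rho+2\alpha D\equiv\sigma\pmod{(4,2D^2)} .$$
The coefficient of $Z^2$ is $t/(d(d-m))$. Modulo $4$, $Z^3$ and the left ideal of $P$, we have $2ZD^2\equiv0$ and $Z^2D^2\equiv(m+2)Z^2D$. Therefore
$$D(D-m-2)\equiv\sigma Z+tZ^2\big(1+m-(2+3m)D+3D^2\big)\equiv\sigma Z+(1+m)tZ^2 .$$
Thus $A_1\equiv A_2\equiv0$, $B_1\equiv\sigma$ and $B_2\equiv(1+2n)t\bmod4$. With (2) and (7), this shows that $Q'_\alpha$ satisfies the congruences in (2) of the proposition.

*Step 3.* Modulo $2$ we have $Q_\alpha'\equiv(n+1)^2+(A/2)^2+B$, which involves only even powers of $\alpha$. Choose a homogeneous lift $T$ of its tail with coefficients in $\mathbb Z_2\langle n,\sigma/2,t\rangle$. Let $Q'$ be the potential with tail $T$ obtained from $Q'_\alpha$ by Lemma 2.1. It remains to show that $Q'$ is even in $\alpha$.

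Work over $R=\mathbb Z_2[[n,\sigma/2,\alpha,\lambda]]$, with $I$ the maximal ideal, and replace $y$ by $\exp(-2\lambda x)y$. In (4), this replaces $(\alpha,\rho)$ by $(\alpha-2\lambda,\rho+4n\lambda)$ and adds $2\lambda(\alpha-\lambda)y_{j-2}$ on the right. Nothing changes modulo $2$. So Step 1 and Lemma 2.1 give a potential $Q'(\lambda)$ with tail $T$. By uniqueness, its values at $\lambda=0$ and $\lambda=\alpha$ are $Q'$ and the image of $Q'$ under $\alpha\mapsto-\alpha$.

Consider the formal solutions with exponents $0$ and $h$ over the fraction field of $R$, where $x^h=xZ^n$. Both satisfy $\partial_\lambda Y_0=-2ZY_3$. After reduction modulo $P$, this reads $\partial_\lambda Y_0=(a+b\theta)Y_0$, with the same $a,b\in R[[Z]]$ for both. The ratio $g$ of the two $Y_0$ therefore satisfies $\partial_\lambda g=b\,\theta g$. A relation $\partial_\lambda g=\xi\,\theta g$ with $\xi\in R[[Z]]$ persists after the change of coordinate.

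The potential is $1-2Z^2\{g\}$, so $\partial_\lambda Q'(\lambda)=\mathcal L_\xi Q'(\lambda)$. The left side has zero tail. By Lemma 2.1 (1), $\xi=0$. Hence $Q'(\lambda)$ is independent of $\lambda$. ∎

### 3.3. Shifting

Let $Q$ be cubic with exponent $h=4n+3$. Put
$$r=-\frac\sigma{1+2n},\qquad s=t-r^2,\qquad \sigma^*=-(1+2n)\Big(r+\frac1s\Big).\tag{8}$$

**Proposition 3.3.** *There is a cubic potential $Q'$ over $\mathbb Z_2\langle n,\sigma^*,s^{\pm1}\rangle$ with exponent $4n+1$, log-free whenever $Q$ is, with $(\sigma',t')\equiv(\sigma^*,s)\bmod2$. Where $\sigma'$ is divisible by $2$, we have*
$$t\equiv t'-t'^{-2}\pmod4 .$$

*Proof.* Take the equation in the form $\theta(\theta-h)y=(2\sigma x+tx^2+2x^3)y$, and put $w=\theta y-rxy$. Then $(\theta-h+rx)w=x^2(s+z)y$. With $\lambda=z/(s+z)$, we get
$$(\theta-2-rx-\lambda)(\theta-h+rx)w=x^2(s+z)w .$$
Since $\theta\lambda=\lambda-\lambda^2$, formula (1) gives the potential
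$$(4n+1)^2-4(1+2n)(rz+\lambda)+(rz+\lambda)^2+2\lambda^2+z^2(s+z).$$
Its linear coefficient is $4\sigma^*$. Its quadratic coefficient is $s+\sigma^{*2}+2s^{-2}$ modulo $4$, and its cubic coefficient is $1$ modulo $2$. Apply Lemma 2.2. If $2\mid\sigma^*$, then $t\equiv s+s^{-2}$ and $t'\equiv s+2s^{-2}\bmod4$. ∎

Suppose that $Q$ is log-free over $\mathcal O_E$ and that $\sigma^3+t\sigma+1\in\mathfrak m$. Then $\bar s=1/\bar\sigma$, so the shift is defined and $\sigma'\in\mathfrak m$. By Proposition 3.2 (1), $\sigma'\in2\mathcal O_E$. So the shift can be followed by quartering.

### 3.4. Inverting the transformations

A *chart* is a family of potentials parameterized by $(h,c_1,t)$ in a polydisc, whose tail is given by integral power series. The cubic potentials form a chart. On charts, Lemma 2.2 and Propositions 3.1, 3.2 and 3.3 give the maps
$$(\sigma,t)\mapsto(\sigma',t'),\quad(\kappa,\gamma+\epsilon)\mapsto\Big(\frac{c_1'}2,\frac{t'}{\pi^2}\Big),\quad\Big(\frac\sigma2,t\Big)\mapsto\Big(\frac{c_1'}2,t'\Big),\quad(\sigma^*,s)\mapsto(\sigma',t').$$
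Each is congruent to the identity modulo $2$, so it has an inverse given by integral power series over $\Lambda$. In particular, the outputs of quartering form a chart. Using (5) and (8), we obtain the following.

$(*)$ *Each transformation has an injective analytic inverse. There is a constant $c>0$ such that the image under this inverse of any ball of radius $r$ in its domain contains the ball of radius $cr$ about the image of the center.*

## 4. The Hecke operator as a differential equation

For an even weight $k\ge4$, put $h=(k-2)/4$ if $k\equiv2\bmod4$, and $h=-k/4$ otherwise.

**Proposition 4.1.** *There is a potential $Q_{h,b}$ with exponent $h$ over $R=\mathbb Z_2\langle h,b\rangle$ such that*
$$c_1\equiv2b,\quad c_2\equiv2b+2h\pmod4,\qquad c_3\equiv c_4\equiv1\pmod2,$$
*and such that, if $k\in\mathrm{Wt}(E)$, then $Q_{h,b}$ is log-free for some $b\in\mathcal O_E$.*

### 4.1. Spherical harmonics

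Let $f$ have level 8 and weight $k=2\ell+2$, and let $\mathcal H$ be the Hurwitz order. The component of $f$ at $2$ has conductor exponent $3$ and trivial central character, so it is supercuspidal. Hence $f$ transfers to the Hamilton quaternions [JL]. The transfer at $2$ is trivial on $1+2\mathcal H_2$ and has no vector fixed by $1+(1+i)\mathcal H_2$ [BH, §56]. The quotient of these groups is a Klein four group. Its three nontrivial characters are conjugate, so each of them occurs.

The order $\mathcal H$ has class number one, and $\mathcal H^\times/\pm1\cong(\mathcal H/2)^\times$. So the quaternionic forms of level $1+2\mathcal H_2$ are the forms of degree $\ell$ in $X_1,X_2,X_3$ modulo $X_1^2+X_2^2+X_3^2$. The Klein group acts by the half-turns about the axes. Moreover $T_5=5^\ell\Sigma$, where $\Sigma$ is the sum of the six rotations given by $1\pm2i$, $1\pm2j$, $1\pm2ij$.

Consequently $5^{-\ell}a_5(f)$ is an eigenvalue of $\Sigma$ on the isotypic space with basis
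$$X_1^{2i+1}X_2^{2j+1}\ \ (\ell\text{ even}),\qquad X_1^{2i}X_2^{2j}X_3\ \ (\ell\text{ odd}),\qquad i+j=|h|-1 .$$
For $k=4$ and $k=6$ this gives the familiar values $a_5=-2$ and $a_5=-74$.

Let $J_1=-(X_2\partial_3-X_3\partial_2)^2$, and define $J_2,J_3$ similarly. Then $J_1+J_2+J_3=L$, where $L=\ell(\ell+1)=2h(2h+1)$. Let $\eta$ be the 2-adic logarithm of $(1+2i)/(1-2i)$, so that $\eta^2\in16\mathbb Z_2^\times$. We have
$$\Sigma=\sum_a2\cosh(\eta\sqrt{J_a})=6+\eta^2L+\frac{\eta^4}6\Big(\frac12\sum_aJ_a^2+4\sum_aG(J_a)\Big)\tag{9}$$
with $G\in\mathbb Z_2\langle X\rangle$.

Call the basis vectors $e_j$. With the upper sign for $\ell$ even,
$$J_1e_j=(2j+1)^2e_j+2j(2j\pm1)e_{j-1},\qquad J_2e_j=(2i+1)^2e_j+2i(2i\pm1)e_{j+1}.$$
Let $F=z^{-1}D(D-2h)$ and $V=x^{\min(0,h)}E[[x]]/x^{\max(0,h)}E[[x]]$. Compare the diagonal entries and the products of opposite off-diagonal entries. We see that the pair $(J_1,J_2)$, transposed if $h<0$, is conjugate to the pair
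$$J_1=(D+1)^2+F,\qquad J_2=(D+1-2h)^2+(D+1)(D-1-2h)z$$
acting on $V$.

### 4.2. Proof of Proposition 4.1

Let $\mathcal U$ be the $(2,z,D,F)$-adic completion of the $R$-algebra generated by $z,D,F$. We have
$$[D,z]=2z,\qquad[F,D]=2F,\qquad[F,z]=4(D+1-h),$$
and $\mathcal U/2=(R/2)[[z,D,F]]/(zF-D^2)$. Put $u=J_1-1$ and $\tau=J_1+J_2-2$. The commutation relations give $[u,\tau]\equiv4(D\tau+D+1+h)\bmod8$. Up to a constant, the bracket in (9) is an element
$$\Omega\equiv u^2+\tau^2-u\tau+\tfrac12[u,\tau]+(3-L)\tau\pmod{4\mathcal U}.$$

Conjugate by $\exp(x)$. This acts on $V$, and it sends $D$ to $D+z$ and $F$ to $F+2D+2(1-h)+z$. Afterwards
$$\begin{aligned}u&\equiv F+z+D^2+z^2+2zD+2(1+h)&&\pmod4,\\ \tau&\equiv F+zD^2+z^3+2(1+h+hz+D+D^2+hzD)&&\pmod{(4,2z^2)},\\ \tfrac12[u,\tau]&\equiv2(D\tau+D+z+1+h)&&\pmod4.\end{aligned}$$

Modulo $2$, the element $\Omega$ is thus a series in $z$ and $F$ alone, with linear term $F$. Solving $\tau(1+u+\tau)=u^2$ gives $\tau=z^2+z^3+O(z^4)$ and $F=z^2+O(z^4)$. Hence $M=\mathcal U/\mathcal U(\Omega-2b)$ is free over $R[[z]]$ with basis $1,D$. In $M$ we can write
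$$F=z^{-1}(AD+B),\qquad A\equiv0,\quad B\equiv z^3+O(z^5)\pmod2,$$
with $A,B\in zR[[z]]$. Define $Q_{h,b}$ by (2).

The element $z^2$ is central modulo $4$, so we may compute in $M/(4,z^2)$. There write $F=2w$. Then $D^2=2hD+2zw$, so
$$\tau=2(w+1+h+hz+D).$$
The operators $\tau$ and $u-z$ kill $M/(2,z^2)$, and $[u,z]\equiv0\bmod4$. Hence $u^2=\tau^2=0$ and $u\tau=z\tau$ in $M/(4,z^2)$. The relation $\Omega=2b$ becomes
$$(1+z)(w+1+h+hz+D)+D+z+1+h\equiv b\pmod{(2,z^2)}.$$
Its solution is $w\equiv b(1+z)+zD$. Thus $A_1\equiv0$, $A_2\equiv2$ and $B_1\equiv B_2\equiv2b\bmod4$. The stated congruences follow from (2).

Finally, $z,D,F$ act on the basis $x^j$ of $V$ by matrices divisible by $2$, and so does $\Omega$. If $k\in\mathrm{Wt}(E)$, then $\Omega$ has an eigenvalue $2b$ on $V$ with $b\in\mathcal O_E$. An eigenvector is killed by $F-z^{-1}(AD+B)$. It extends, coefficient by coefficient, to a Laurent series solution of the differential equation. There is a second solution with leading term $x^{\max(0,h)}$. So $Q_{h,b}$ is log-free. ∎

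The map $b\mapsto c_1/2$ is invertible, so we may write $c_2=\psi(h,c_1/2)$. We embed the family $Q_{h,b}$ in a chart by replacing $c_2$ with a free variable $t$, and $c_4$ with $c_4+t^2-\psi^2$. We call this the *initial chart*. It satisfies the hypothesis of Proposition 3.1 with $\epsilon=1$, and the potentials $Q_{h,b}$ form the surface $t=\psi$ in it.

## 5. Orbits over a fixed field

An *orbit* is an infinite sequence of potentials over $\mathcal O_E$, with exponents in $\mathbb Z_2$, which starts at some $Q_{h,b}$ and proceeds by the following moves.

- If $h$ is even, the move $\mathsf H$ is halving. The new exponent is $h/2$.
- If $h\equiv\varepsilon\bmod4$ with $\varepsilon=\pm1$, we first make the potential cubic by Lemma 2.2. Then we apply one of two moves.
  - The move $\mathsf K_\varepsilon$ is quartering, applied with exponent $\varepsilon h$. The new exponent is $(h+3\varepsilon)/4$.
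  - The move $\mathsf S_\varepsilon$ is shifting, applied with exponent $-\varepsilon h$, followed by quartering. The new exponent is $(h-\varepsilon)/4$.

Here we use that a potential depends only on $h^2$. The integrality conditions needed for each move are part of the definition. Except at the first step, halving is applied with $\epsilon=0$. Indeed, an output of quartering has $c_4\equiv t^2\bmod 2$, and an output of halving has $c_4=0$ and $\pi^2\mid t$.

By Lemma 2.3 and Section 3, every log-free $Q_{h,b}$ over $\mathcal O_E$ starts an orbit. The conditions defining an orbit are closed, so the set of orbits is compact.

The effect of the transformations on $t$ is as follows.
$$\begin{aligned}&\text{Quartering:}&&t'\equiv t\ \text{ or }\ t'\equiv-t\bmod4,\ \text{ as the new exponent is odd or even.}\\&\text{Shifting:}&&t\equiv t'-t'^{-2}\bmod4.\\&\text{Halving }(\epsilon=0):&&t\equiv(t'/\pi^2)^2\bmod\pi^5.\end{aligned}\tag{10}$$

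If the initial exponent is odd, the first cubic potential has $t\equiv2\bmod4$. If it is even, then $\gamma^2\equiv t\equiv2\gamma\bmod\pi^5$. This forces $\gamma\in\pi^2\mathfrak m$, so after the first move $t\in\pi^2+\pi^4\mathfrak m$.

**Lemma 5.1.** *An orbit with finitely many moves $\mathsf H$ has finitely many moves $\mathsf S$.*

*Proof.* After the last $\mathsf H$, or at the start if there is none, we have $\bar t=0$. Each $\mathsf S$ replaces $\bar t$ by a preimage under $s\mapsto s+s^{-2}$. This map sends $0$ to its fixed point $\infty$, so the successive preimages are distinct. The residue field of $E$ is finite. ∎

A *loop* is either a single move $\mathsf K_\pm$ or a *long loop*
$$\mathsf S\,\mathsf K^i\,\mathsf H\,\mathsf K^j\,\mathsf H\qquad(i,j\ge0),$$
read from left to right, with arbitrary signs on $\mathsf S$ and on each $\mathsf K$. Let
$$\mathbb B=\{(h,\sigma,t):h\in1+2\mathcal O,\ \sigma\in\mathcal O,\ t\in2+\pi^5\mathcal O\},$$
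viewed as a polydisc of cubic potentials.

**Proposition 5.2.** *Consider an orbit with infinitely many moves $\mathsf H$. If the initial exponent is even, the orbit begins with $\mathsf H\mathsf K^j\mathsf H$ for some $j\geq 0$. From there on, or from the start if the initial exponent is odd, it is a concatenation of loops, each starting in $\mathbb B$.*

*Proof.* Say that $t$ has *depth* $j\ge0$ if
$$t\equiv w+a_0\pi^2+\sum_{i=1}^ja_i\pi^{4-2^{-i}}\pmod{\pi^4},$$
with $w,a_i\in W$, and with $a_j$ a unit if $j>0$. The class of $t$ modulo $\pi^4$ determines $j$ and the class of $w$ modulo $4$. The orbit starts in depth $0$.

Quartering preserves the depth. So does shifting, since $t'\equiv w'+(t-w)\bmod\pi^4$, where $w'\in W$ is a root of $w'-w'^{-2}=w$. For halving, write $w\equiv a^2+2a'\bmod4$. Taking square roots of the coefficients modulo $2$, we find from (10) that
$$t'\equiv a\pi^2+2\sqrt{a_0}+\sqrt{a'}\,\pi^{7/2}+\sum_{i=1}^j\sqrt{a_i}\,\pi^{4-2^{-i-1}}\pmod{\pi^4}.$$
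So halving raises the depth by one, unless $j=0$ and $w$ is a square modulo $4$. But $\mathcal O_E/\pi^4$ is finite. Hence the depth is always $0$, and $w$ is a square modulo $4$ at every halving with $\epsilon=0$.

Consider a run of odd exponents starting with $w\equiv2c\bmod4$, where $c\in\{0,1\}$. Direct expansion shows that
$$w'\equiv2c+2b'-b'^4\quad\Longrightarrow\quad w'-w'^{-2}\equiv2c+2b-b^4\pmod4,\qquad b=b'+b'^{-2},$$
for any $c\in W$ and $b'\in W^\times$. So throughout the run $w\equiv2c+2b-b^4$, where $\bar b^4=\bar t$. When the exponent becomes even, the sign changes and $w\equiv b^4+2(b+c)$. This is a square only if $\bar t=\bar c$. As in Lemma 5.1, it follows that the run contains no shift if $c=0$, and exactly one if $c=1$.

Modulo $\pi^4$, the orbit therefore repeats the following cycle.

- The exponent is odd and $t\equiv2$.
- A single shift gives $t\equiv-1$.
- The exponent becomes even, with $t\equiv1$.
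- Halving gives $t\equiv\pi^2$, and only moves $\mathsf K$ occur until the next halving.
- That halving gives $t\equiv2$. The exponent is then odd, since $2$ is not a square modulo $4$.

At each stage write $t=t_0+\pi^4u$, with $t_0\in\{2,-1,1,\pi^2\}$ as in this list. By (10),
$$u\equiv u'^2\bmod\pi\ \text{ for halving},\qquad u\equiv u'\bmod\pi\ \text{ otherwise.}\tag{11}$$
Initially $u\in\mathfrak m$, so $u\in\mathfrak m$ at every stage. Thus each $u$ is congruent modulo $\pi$ to arbitrarily high powers of elements of $\mathfrak m\cap E$. Hence $u\equiv0\bmod\pi$. ∎

## 6. The remaining orbits

Let $\mathbb B'\supset\mathbb B$ be defined like $\mathbb B$, with $\pi^4$ in place of $\pi^5$. For a loop $w$, let $\Phi_w$ be the composite of the inverses of its moves. By Section 3.4 and (11), it is an injective analytic map $\mathbb B'\to\mathbb B'$ which preserves $\mathbb B$. We identify $\mathbb B$ with the unit polydisc using the coordinates $(h-1)/2$, $\sigma$ and $(t-2)/\pi^5$.

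If $w$ is a long loop, then $\Phi_w$ is constant modulo $\pi$ on $\mathbb B$. To see this, undo the moves one at a time. At the last halving, $\kappa\equiv0$ and $\gamma\equiv\pi\bmod2$. At the earlier halving, we then have $\pi\mid\kappa$ and $\gamma\equiv1\bmod2$, so $t\equiv1\bmod4$ by (5). Undoing the remaining moves gives $t\equiv2\bmod4$, $\sigma\equiv1\bmod2$, and $h$ constant modulo $4$.

Give each move $\mathsf K_\pm$ or $\mathsf S_\pm$ the weight $1/4$, and give $\mathsf H$ the weight $1/2$. Let $p_w$ be the product of the weights in $w$. Then $\Phi_w$ acts on $h$ by an affine map which multiplies Haar measure by $p_w$. Also
$$\sum_wp_w=\tfrac12+\tfrac12\cdot2\cdot\tfrac12\cdot2\cdot\tfrac12=1 .$$

Let $\omega=(w_1,w_2,\dots)$ be a sequence of independent loops with this distribution. The expected number of moves in a loop is finite. If $\omega$ contains infinitely many long loops, then $\bigcap_m\Phi_{w_1}\cdots\Phi_{w_m}(\mathbb B)$ is a single point $x(\omega)$, with coordinates in $\Lambda$. Let $\nu$ be the law of $x(\omega)$ and let $\mathcal X$ be its support. The set $\mathcal X$ is compact and is stable under each $\Phi_w$ and under $h\mapsto-h$.

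### 6.1. Zariski density

**Proposition 6.1.** *An analytic function $G$ on $\mathbb B$ which vanishes on $\mathcal X$ is zero.*

*Proof.* Let $\Gamma$ be the line $h=1$, $\sigma=0$. We first show that $\mathcal X\cap\Gamma$ is infinite.

Write $\Phi_\pm$ for the inverses of $\mathsf K_\pm$. They are defined for all $t\in\mathcal O$ and are homogeneous. A potential with exponent $1$ is log-free exactly when $c_1=0$, so $\Phi_+$ preserves $\Gamma$. Moreover $\Phi_+$ multiplies $h-1$ by $4$, and its $\sigma$-component is divisible by $4$. So its iterates attract $\mathbb B$ to $\Gamma$, and $\mathcal X\cap\Gamma\neq\emptyset$. Likewise, the iterates of $\Phi_-$ attract $\mathbb B$ to the line $h=-1$, $\sigma=0$.

Let $\mu(n)$ be the derivative $\partial t'/\partial t$ at $\sigma=t=0$ of quartering followed by Lemma 2.2. We claim that
$$\mu\in1+2n+4\mathbb Z_2[[n]].$$
Apply Lemma 2.2 over $\mathbb Z_2[[n]][t]/(t^2)$, with $I=(2,n)$ and $\sigma=0$. By homogeneity, $c_1'=0$ and $\phi$ has no quadratic term. So $\phi$ multiplies $t'$ by $\phi'(0)^2$ modulo $4$, and $c_3'$ by $\phi'(0)^3$ modulo $2$. Hence $\phi'(0)\equiv1\bmod2$, and the claim follows from Proposition 3.2.

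By homogeneity and (10), the $t$-component of $\Phi_-^m(1,0,t)$ is $t\,g_m(t^3)$ with $g_m\in1+4\mathbb Z_2\langle t^3\rangle$. For even $m>0$, the claim gives
$$g_m(0)^{-1}=\mu(-2)\mu(-8)\cdots\mu(-2\cdot4^{m-1})\equiv5\pmod8 .$$
Pass to a coefficientwise limit along a subsequence. We obtain a series $U(t)=t(1+4g(t^3))$, with $g\in\mathbb Z_2[[t^3]]^\times$, which preserves the set of $t$-coordinates of $\mathcal X\cap\Gamma$. By induction, the $2^i$-th iterate of $U$ is $t(1+2^{i+2}\cdot\text{unit})$. So this set is infinite.

Now let $w=\mathsf S_+\mathsf H\mathsf H$, so that $\Phi_w$ acts on exponents by $h\mapsto16h+1$. By (11),
$$\Phi_w^m(1,0,2+\pi^4u)=\big(h_m,\ \sigma_m(u),\ 2+\pi^4U_m(u)\big),\qquad U_m\equiv u^{4^m}\bmod\pi .$$
The disc $|u|^{4^m}\le|\pi|$ is mapped injectively into $\mathbb B$, and it covers the $t$-disc of $\mathbb B$ with degree $4^m$. The pullback of $G$ to this disc has infinitely many zeros, so it vanishes. Hence $G(h_m,\cdot,t)$ has at least $4^m$ zeros for all but finitely many $t$.

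Suppose $G\ne0$. The $h_m$ converge to $-1/15$ without being equal to it. Dividing $G$ by a power of $15h+1$, we may assume that $G(-1/15,\cdot,\cdot)\ne0$. For large $m$, the function $G(h_m,\cdot,\cdot)$ has the same normalized reduction as $G(-1/15,\cdot,\cdot)$. For $t$ outside finitely many residue classes, the degree in $\sigma$ of this reduction bounds the number of zeros. This is a contradiction. ∎

### 6.2. Analytic surfaces have measure zero

**Proposition 6.2.** *If $G\ne0$ is an analytic function on $\mathbb B$ over $\mathbb Q_2(\pi)$, then $\nu(G=0)=0$.*

*Proof.* Suppose not. Put $G_m=G\circ\Phi_{w_1}\cdots\Phi_{w_m}$. Then $\nu(G_m=0)$ is the probability that $G(x(\omega))=0$, given $w_1,\dots,w_m$. Fix a long loop $w$. By martingale convergence and the law of large numbers, we can choose $\omega$ such that:

- $\nu(G_m=0)\to1$;
- $w$ occurs in $\omega$ with positive frequency;
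- the first $m$ loops contain $O(m)$ moves.

By $(*)$, the image of $\Phi_{w_1}\cdots\Phi_{w_m}$ contains a ball of radius $e^{-O(m)}$ about $x(\omega)$. Since $G$ vanishes to finite order at $x(\omega)$, the supremum norms satisfy $\|G_m\|\ge e^{-O(m)}$. These norms are non-increasing. So there are $c'>0$ and infinitely many $m$ with
$$w_{m+1}=w,\qquad\|G_{m+1}\|\ge c'\|G_m\| .$$

The map $\Phi_w$ is constant modulo $\pi$, and $\mathbb Q_2(\pi)$ is locally compact. Hence composition with $\Phi_w$ sends bounded sets of analytic functions to relatively compact sets. After scaling, a subsequence of these $G_{m+1}$ therefore converges uniformly to a function $G_\infty\ne0$. We have $\nu(|G_\infty|\le\delta)=1$ for every $\delta>0$. So $G_\infty$ vanishes on $\mathcal X$, contrary to Proposition 6.1. ∎

## 7. Proofs of Theorems 1.1 and 1.2

### 7.1. Proof of Theorem 1.1

Let $\mathcal Z\subset\mathbb Z_2$ be the set of initial exponents of orbits. It is compact. By Proposition 4.1, the closure of $\mathrm{Wt}(E)$ lies in $(4\mathcal Z+2)\cup(-4\mathcal Z)$. So it suffices to show that $\mathcal Z$ is null. There are countably many finite words in the moves, and each acts on exponents by an affine map. We may therefore fix an initial word and consider the exponent at its end.

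Suppose first that an orbit has finitely many moves $\mathsf H$. By Lemma 5.1, it eventually consists of moves $\mathsf K_\pm$. For every $m$, the exponent at that stage lies in a fixed union of $2^m$ balls of measure $4^{-m}$. So it lies in a null set.

Now suppose that the orbit has infinitely many moves $\mathsf H$. By Proposition 5.2, after an initial word it reaches a point $x(\omega)\in\mathbb B$. Pull back the function $t-\psi$ from the initial chart to $\mathbb B$, using the inverse of this word. By $(*)$, we get a nonzero analytic function $G$, and $G(x(\omega))=0$. By Proposition 6.2, $\omega$ lies in a null set depending only on the initial word.

This null set can be covered by cylinders of arbitrarily small total probability. On a cylinder of probability $p$, the exponent of $x(\omega)$ lies in a ball of measure $p/2$. So these exponents also form a null set. ∎

### 7.2. Proof of Theorem 1.2

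Fix $d$. There are finitely many extensions of $\mathbb Q_2$ of degree at most $d$, so some $E$ contains them all. If $d(k)\le d$, then $k\in\mathrm{Wt}(E)$. A compact null subset of $\mathbb Z_2$ is covered by finitely many residue classes of arbitrarily small total measure. By Theorem 1.1, the set $\{k:d(k)\le d\}$ therefore has density zero. Since this holds for every $d$, a diagonal argument gives a set of density one along which $d(k)\to\infty$. ∎
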